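\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ACC}{\mathsf{ACC}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\ENP}{\mathsf{E}^{\mathsf{NP}}}
\newcommand{\Ppoly}{\mathsf{P}/\mathrm{poly}}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\SYMAND}{\mathrm{SYM}\circ\mathrm{AND}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\size}{\operatorname{size}}
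\newcommand{\depth}{\operatorname{depth}}

\title{Lower Bounds for $\ACC$-Formulae of Sublogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Williams [\emph{J.\ ACM}, 2014] proved that $\NEXP$ has no polynomial-size constant-depth circuits with AND, OR and $\MOD_m$ gates. Chen and Papakonstantinou [\emph{SIAM J.\ Comput.}, 2019] extended this to depth $o(\log n/\log\log n)$, the limit for \emph{circuits} short of separating $\NEXP$ from $\NC^1$. For \emph{formulae}, that limit lies at depth $\Theta(\log n)$. We close the remaining gap: $\NEXP$ has no polynomial-size depth-$d$ formulae with AND, OR and $\MOD_m$ gates whenever
\[ d\cdot\log m=o(\log n). \]
With $O(\log n)$ in place of $o(\log n)$, such formulae compute exactly $\NC^1$.

The main step is a depth reduction. For fixed $m$, every formula of size $S$ and depth $d$ has an equivalent $\SYMAND$ circuit of size $2^{(2+\frac1d\log S)^{O(d)}}$, where the earlier bound was $2^{(\log S)^{O(d)}}$. This also gives a deterministic \#SAT algorithm, and a size lower bound of $2^{d\cdot n^{\Omega(1/d)}}$ for $\ENP$ at every depth $d=o(\log n)$.
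\end{abstract}

\section{Introduction}

No language in $\NEXP$ is known to require Boolean formulae of superpolynomial size. A natural way to approach this problem is to allow gates of unbounded fan-in, restrict the depth, and then let the depth grow as far as possible. For polynomial-size \emph{circuits} this approach meets $\NC^1$ at depth $\Theta(\log n/\log\log n)$. For polynomial-size \emph{formulae} it meets $\NC^1$ at depth $\Theta(\log n)$.

With AND and OR gates alone, both limits have been reached. H{\aa}stad \cite{Hastad} proved that depth-$(d+1)$ circuits for parity have size $2^{\Omega(n^{1/d})}$. Rossman \cite{Rossman} proved the bound $2^{\Omega(d(n^{1/d}-1))}$ for formulae, which is superpolynomial for every $d=o(\log n)$. The picture is similar when parity gates are added. The circuit lower bounds are due to Razborov \cite{Razborov} and Smolensky \cite{Smolensky}, and Rossman and Srinivasan \cite{RS} obtained the additional factor $d$ in the exponent for formulae.

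Gates that count modulo a composite number $m$ have proved much harder to handle. Yao \cite{Yao} and Beigel and Tarui \cite{BT} showed that a circuit of size $S$ and depth $d$ with such gates can be rewritten as a symmetric function of ANDs, of size $2^{(\log S)^{2^{O(d)}}}$. Williams \cite{Williams14} turned this into a satisfiability algorithm and deduced that $\NEXP\not\subseteq\ACC^0$. At constant depth, his theorem was later extended to a bottom layer of threshold gates \cite{Williams18} and to nondeterministic quasi-polynomial time \cite{MW}. As for growing depth, Wang \cite{Wang} reached $o(\log\log n)$. Chen and Papakonstantinou \cite{CP} then improved the depth reduction to $2^{(\log S)^{O(d)}}$, and the lower bound to depth $o(\log n/\log\log n)$. Recently, Osaki and Mori \cite{OM} proved a bound of the form $(\log S)^{O(d)}$, with a small explicit exponent, on the degree of approximating torus polynomials. All these depth reductions lose at least a factor $\log S$ per layer. They therefore say nothing about polynomial-size formulae whose depth lies between $\log n/\log\log n$ and $\log n$. Our main result covers this range, and allows the modulus to grow as well.

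\begin{theorem}\label{thm:nexp}
There is a language in $\NEXP$ that has no polynomial-size formulae of depth $d(n)$ with AND, OR, NOT and $\MOD_{m(n)}$ gates, for any functions $d(n)\ge1$ and $m(n)\ge 2$ such that $d(n)\log m(n)=o(\log n)$.
\end{theorem}

The two extreme cases are constant modulus with depth $o(\log n)$, and constant depth with an arbitrary modulus $n^{o(1)}$. The theorem does not separate $\NEXP$ from $\NC^1$. It would do so if $o(\log n)$ could be replaced by $\varepsilon\log n$ for some fixed $\varepsilon>0$ (see Proposition~\ref{prop:nc1}).

Theorem~\ref{thm:nexp} rests on a depth reduction tailored to formulae. Call a formula with AND, OR and $\MOD_m$ gates, of depth at most $d$ and size at most $S$, an \emph{$(m,d,S)$-formula}. Let $r$ be the number of distinct prime factors of $m$, and put
\begin{equation}\label{eq:lambda}
\lambda(m,d,S):=m^d\left(\left\lceil\frac{\log S}{d}\right\rceil+1\right)^{rd}.
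\end{equation}
For $S=n^{O(1)}$ and $d\log m=o(\log n)$, this quantity is $n^{o(1)}$.

\begin{theorem}\label{thm:reduction}
Let $F_1,\dots,F_T$ be $(m,d,S)$-formulae on $n$ variables, and let $k=\lambda(m,d,S)^{72}\log(2T)$. There are a function $H\colon\Z\to\Z$ and a multilinear integer polynomial $P$, of degree at most $k$ and with coefficients of total absolute value at most $2^k$, such that
\[ F_1(x)+\dots+F_T(x)=H(P(x))\qquad\text{for all }x\in\zo^n. \]
Both can be constructed deterministically in time $2^{O(k)}\poly(n)$, and $H$ can then be evaluated at any value of $P$ in time $\poly(k)$.
\end{theorem}

We have not optimised the constant $72$. The theorem has the following further consequences.

\begin{corollary}\label{cor:main}
There are absolute constants $C,c>0$ such that the following hold, with $\lambda=\lambda(m,d,S)$.
\begin{enumerate}
\item Depth two: every $(m,d,S)$-formula has an equivalent $\SYMAND$ circuit with at most $2^{\lambda^C}$ AND gates, each of fan-in at most $\lambda^C$.
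\item \#SAT: the satisfying assignments of an $(m,d,S)$-formula on $n$ variables can be counted deterministically in time $2^{n-n/\lambda^C}\poly(n,m,d,S)$.
\item Exponential lower bounds: there is a language in $\ENP$ such that, for every fixed $m$ with $r$ distinct prime factors and every $d=d(n)=o(\log n)$, it has no depth-$d$ formulae with AND, OR and $\MOD_m$ gates of size $2^{d\cdot n^{c/(rd)}}$.
\end{enumerate}
\end{corollary}

A depth-$d$ circuit with $w$ wires unfolds to a formula of size $w^d$. So the last item contains the known form $2^{n^{\Omega(1/d)}}$ of the circuit lower bound, and it gains the same factor $d$ in the exponent as the results of \cite{Rossman,RS}. Our lower bounds continue to hold when the leaves of the formula are arbitrary linear threshold functions (see Sections~\ref{sec:thr} and~\ref{sec:lower}).

\subsection{Proof Overview}

Following Yao \cite{Yao} and Beigel and Tarui \cite{BT}, we remove the layers of gates from the top down. At every stage we hold an integer polynomial in the gates of the current layer, whose value determines the output. Its degree is at most $k$, and its coefficients have total absolute value at most $2^k$. Everything depends on how fast $k$ grows. If each layer multiplies $k$ by $\log S$, or even by $d$, then $k$ exceeds $n$ once $d$ is of order $\log n/\log\log n$. We show that each layer need only multiply $k$ by a power of the logarithm of the \emph{fan-in}, however large the circuit is and however large $k$ has become.

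Suppose that the current layer consists of $\MOD_p$ gates of fan-in $f$, for a fixed prime $p$. The value of the polynomial is determined by its residue modulo $p^{O(k)}$. When a product of $k$ gates is expanded in the gates of the layer below, the coefficients of all monomials of degree above $O(k)$ vanish modulo $p^{O(k)}$. Moreover, this product involves only $kf$ gates of the layer below. The number of surviving monomials is thus
\[ \binom{kf}{\le O(k)}=f^{O(k)}. \]
The point is that the $k$ upstairs cancels against the $k$ downstairs, so that $k$ grows by a factor of only $O(\log f)$. A layer of AND and OR gates is first turned into a sum of parities by means of a small-bias set, and the same count then applies.

Formulae enter in just one place. A formula of size $S$ and depth $d$ can be rebalanced to have fan-in about $S^{1/d}$ and depth $2d$. The loss per layer is then a power of $\frac1d\log S$. The lower bounds follow from Theorem~\ref{thm:reduction} by Williams's algorithmic method \cite{Williams13,Williams14}.

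Several of the ingredients are known. That a product of modular gates can be removed with only linear growth in the degree is the insight of Chen and Papakonstantinou \cite{CP}. We obtain it from a standard finite-difference argument, which is also used by Osaki and Mori \cite{OM}. Their work also approximates conjunctions by sampled characters, and obtains a linear dependence on the modulus for a single gate. Small-bias sets were used to derandomise the polynomial method by Chan and Williams \cite{CW}. The rebalancing is the Kraft-inequality argument of Golumbic \cite{Golumbic} and Lozhkin (see \cite[Section~6.1]{Jukna}). What is new is the depth reduction whose cost depends on the fan-in alone, and the lower bounds that it yields for formulae.

\subsection*{Organization}
Section~\ref{sec:prelims} fixes notation and lists the results that we quote. Section~\ref{sec:layered} brings a formula into a layered form of small fan-in. Section~\ref{sec:layer} shows how to remove one layer, and Section~\ref{sec:reduction} proves Theorem~\ref{thm:reduction}. The \#SAT algorithms are in Section~\ref{sec:sat} and the lower bounds in Section~\ref{sec:lower}.

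\section{Preliminaries}\label{sec:prelims}

Logarithms are binary. The parameters $m\ge2$, $d\ge1$ and $S\ge2$ are integers. We write $m=q_1\cdots q_r$, where the $q_i$ are powers of distinct primes. Note that $2^r\le m$ and $r!\le m$. Running times refer to random-access machines.

\subsection{Formulae and polynomials}

\begin{definition}[formula]
For $A\subseteq\Z_m$, the gate $\MOD_m^A$ outputs $1$ exactly when the sum of its inputs modulo $m$ lies in $A$. A \emph{formula with modulus $m$} is a rooted tree whose leaves are literals or constants, and whose internal nodes are AND, OR or $\MOD_m^A$ gates of any positive fan-in. The set $A$ may differ from gate to gate. The \emph{size} is the number of leaves, and the \emph{depth} is the largest number of gates on a root-to-leaf path.
\end{definition}

The negation of an $(m,d,S)$-formula is again an $(m,d,S)$-formula, by De Morgan's laws and by complementing the sets $A$. So NOT gates can be allowed at no cost. The class is also closed under \emph{projections}, which replace each variable by a literal or a constant.

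Polynomials have integer coefficients and are evaluated only at Boolean points, so we keep them multilinear. We write $y_U=\prod_{j\in U}y_j$. The \emph{weight} of a polynomial is the sum of the absolute values of its coefficients.

\begin{definition}[$k$-polynomial]
A \emph{$k$-polynomial} is a polynomial of degree at most $k$ and weight at most $2^k$.
\end{definition}

A $k$-polynomial has at most $2^k$ monomials, and its values lie in $[-2^k,2^k]$.

\begin{definition}[decoder]
For positive integers $M$ and $b$, the \emph{decoder} $H_{M,b}\colon\Z\to\Z$ replaces its argument by its residue modulo $M$ in $(-M/2,M/2]$, divides by $b$, and rounds to the nearest integer (ties are rounded up).
\end{definition}

\subsection{Quoted results}

The depth reduction uses only the first of the following facts.

\begin{fact}[small-bias sets \cite{NN,AGHP}]\label{fact:bias}
Given $N\ge 1$ and $\varepsilon\in(0,1)$, one can construct in time $\poly(N/\varepsilon)$ a multiset $B\subseteq\F_2^N$ with $|B|\le(2N/\varepsilon)^2$ such that $\bigl|\sum_{u\in B}(-1)^{\langle u,v\rangle}\bigr|\le\varepsilon|B|$ for every nonzero $v\in\F_2^N$.
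\end{fact}

The next fact combines the nondeterministic time hierarchy theorem \cite{SFM,Zak} with the quasi-linear simulation of nondeterministic random-access machines by Turing machines \cite{GS}.

\begin{fact}\label{fact:hierarchy}
There is a language $L\in\NTIME[2^n]$ that no nondeterministic random-access machine accepts in time $2^{n-n^{\Omega(1)}}$.
\end{fact}

\begin{fact}[Ben-Sasson and Viola \cite{BV}]\label{fact:pcp}
For every $L\in\NTIME[2^n]$ there is a function $\ell=\ell(n)$, with $n\le\ell\le n+O(\log n)$, such that the following holds. From $x\in\zo^n$ one can compute in time $\poly(n)$ a $3$-CNF $\psi$ on $\tau=\poly(n)$ variables and maps $\rho_1,\dots,\rho_\tau\colon\zo^\ell\to\zo^\ell$, each output bit of which is a literal or a constant. We have $x\in L$ if and only if some $\pi\colon\zo^\ell\to\zo$ satisfies
\[ \psi\bigl(\pi(\rho_1(z)),\dots,\pi(\rho_\tau(z))\bigr)=1\qquad\text{for all }z\in\zo^\ell. \]
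\end{fact}

We call such a $\pi$ a \emph{valid proof} for $x$. (That $\ell$ depends only on $n$ and is at least $n$ is arranged by adding unused bits.)

\begin{fact}[easy witnesses \cite{IKW,Williams13}]\label{fact:witness}
Suppose that $\NEXP\subseteq\Ppoly$. Then for every $L\in\NEXP$ and every exponential-time verifier for $L$, each $x\in L$ has an accepted witness that is the truth table of a circuit of size $\poly(|x|)$.
\end{fact}

The last fact is needed only for formulae with threshold leaves.

\begin{fact}[Coppersmith \cite{Coppersmith}; see \cite{Williams18}]\label{fact:mm}
An $N\times N^{0.1}$ matrix and an $N^{0.1}\times N$ matrix with integer entries of $O(\log N)$ bits can be multiplied in time $N^2\poly(\log N)$.
\end{fact}

\section{Layered form}\label{sec:layered}

In this section we convert formulae into circuits of small fan-in, in which each layer involves only one prime.

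\subsection{Balancing}

A modular gate of large fan-in will be split into partial sums, so we need nodes that take values in $\Z_m$.

\begin{definition}[$(m,f)$-tree]
An \emph{$(m,f)$-tree} is a rooted tree whose nodes are arranged in levels. The nodes at level $0$ are the leaves, which are literals or constants. A node at level $j\ge1$ has between $1$ and $f$ children, all at level $j-1$, and is one of the following:
\begin{itemize}
\item an AND or OR node, whose children are Boolean;
\item a \emph{sum node}, whose value is the sum in $\Z_m$ of the values of its children;
\item a \emph{test node}, whose Boolean value says whether that sum lies in a given set $A\subseteq\Z_m$.
\end{itemize}
The root is Boolean, and its level is the \emph{height} of the tree.
\end{definition}

\begin{lemma}\label{lem:balance}
For every integer $f\ge2$, an $(m,d,S)$-formula can be converted in polynomial time into an equivalent $(m,f)$-tree with the same leaves and of height at most $d+\log_fS$.
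\end{lemma}

\begin{proof}
By induction, we build for every subformula $G$ a tree of height $D(G)$ with
\[ f^{D(G)}\le f^{\depth(G)}\size(G). \]
For a leaf, $D(G)=0$. Otherwise, let the children of $G$ have trees of heights $D_1,D_2,\dots$, and let $D$ be the least integer with $f^D>\sum_if^{D_i}$. In particular, $D>D_i$ for all $i$.

For $j=1,\dots,D$ in turn, collect the new nodes created at level $j-1$ together with the roots of the trees with $D_i=j-1$. Split them into as few groups of size at most $f$ as possible, and create a parent at level $j$ for each group. Since $\lceil\lceil y\rceil/f\rceil=\lceil y/f\rceil$, induction on $j$ shows that the number of nodes created at level $j$ is
\[ \Bigl\lceil\sum_{i\colon D_i<j}f^{D_i-j}\Bigr\rceil. \]
For $j=D$ this equals $1$, so we have built a single tree. If $G$ is an AND or an OR gate, all the new nodes get that label. If $G$ is a $\MOD_m^A$ gate, the root is a test node for $A$ and the other new nodes are sum nodes. The tree computes $G$, and by the minimality of $D$,
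\[ f^D\le f\sum_if^{D_i}\le f\cdot f^{\depth(G)-1}\size(G).\qedhere \]
\end{proof}

\subsection{Separating the primes}

\begin{definition}[layered circuit]
A \emph{layered circuit of fan-in $2^\kappa$} is a sequence of layers of Boolean nodes. The bottom layer consists of literals and constants. Each node of any other layer reads at most $2^\kappa$ nodes $y_j$ of the layer immediately below. Each such layer is of one of two kinds.
\begin{itemize}
\item In a \emph{Boolean layer}, every node is the AND or the OR of the nodes that it reads.
\item In a \emph{$q$-layer}, where $q$ is a prime power, every node has the form $\varphi(\sum_jc_jy_j)$. Here the $c_j$ are integers and $\varphi\colon\Z\to\zo$ satisfies $\varphi(t+q)=\varphi(t)$ for all $t$.
\end{itemize}
\end{definition}

A layer of either kind can contain a copy of any node of the layer below.

\begin{lemma}\label{lem:layered}
Let $F_1,\dots,F_T$ be $(m,d,S)$-formulae, and let $\kappa=\lceil(\log S)/d\rceil+\lceil\log m\rceil$. One can construct in polynomial time a layered circuit of fan-in $2^\kappa$ and size $\poly(T,m,d,S)$ whose top layer computes $F_1,\dots,F_T$. Above its bottom layer it has $2d$ blocks of layers. Each block consists of a $q_1$-layer, \dots, a $q_r$-layer, and two Boolean layers.
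\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:balance} with $f=2^{\lceil(\log S)/d\rceil}\ge S^{1/d}$. The resulting trees have height at most $2d$, and we make it exactly $2d$ by adding unary AND nodes at the top. Note that $mf\le2^\kappa$.

Represent each Boolean node of the trees by one bit, and each sum node by the $m$ indicator bits of its possible values. It suffices to compute the bits of level $j$ from the bits of level $j-1$ with one block. For a sum or test node $v$ at level $j$, the sum of its children is given modulo $m$ by an integer linear form $L_v$ in at most $mf$ bits of level $j-1$.

Every layer of the block except the last contains a copy of each node of the layer below. In addition:
\begin{itemize}
\item the $q_i$-layer computes the indicator of $L_v\equiv a\pmod{q_i}$, for every $v$ and every $a\in\Z_{q_i}$;
\item the first Boolean layer computes the indicator of $L_v\equiv a\pmod m$, for every $v$ and every $a\in\Z_m$, as an AND of $r$ of the previous indicators.
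\end{itemize}
The second Boolean layer computes the bits of level $j$. A bit of a sum node is a copy of one indicator, and a test node is an OR of at most $m$ indicators. An AND or OR node reads the copies of its at most $f$ children.
\end{proof}

\section{Removing one layer}\label{sec:layer}

Throughout this section we fix two consecutive layers of a layered circuit of fan-in $2^\kappa$, where $\kappa\ge1$. We regard the nodes of the lower layer as independent Boolean variables $y$, and write $g(y)$ for the vector of values of the upper layer. Given a $k$-polynomial $P$ in the upper layer, we look for a polynomial $P'$ in the lower layer whose value determines $P(g(y))$. Running times in this section omit a factor polynomial in the size of the circuit.

The following count is the reason that the loss does not depend on $k$.

\begin{claim}\label{clm:count}
A set of at most $k2^\kappa$ elements has at most $e^k2^{\kappa J}$ subsets of size at most $J$.
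\end{claim}

\begin{proof}
For $N\le k2^\kappa$ we have
\[ \sum_{j\le J}\binom Nj\le2^{\kappa J}\sum_{j}\binom Nj2^{-\kappa j}=2^{\kappa J}(1+2^{-\kappa})^N\le2^{\kappa J}e^k.\qedhere \]
\end{proof}

\subsection{Modular layers}

\begin{lemma}\label{lem:periodic}
Let $q$ be a power of a prime $p$, let $\varphi\colon\Z\to\Z$ satisfy $\varphi(t+q)=\varphi(t)$ for all $t$, and let the $c_j$ be integers. Write $\varphi(\sum_jc_jy_j)=\sum_Ua_Uy_U$ on the Boolean cube. Then $a_U$ is an integer divisible by $p^{\lfloor|U|/q\rfloor}$.
\end{lemma}

\begin{proof}
By periodicity we may assume that all $c_j$ are positive. Let $E$ be the shift operator, $(E\varphi)(t)=\varphi(t+1)$, acting on integer-valued functions of period $q$. Thus $E^q=I$. By M\"obius inversion,
\[ a_U=\sum_{W\subseteq U}(-1)^{|U\setminus W|}\varphi\Bigl(\sum_{j\in W}c_j\Bigr)=\Bigl(\prod_{j\in U}(E^{c_j}-I)\,\varphi\Bigr)(0). \]
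Each factor $E^{c_j}-I$ is a multiple of $E-I$ in $\Z[E]$, so the product is a multiple of $(E-I)^{|U|}$. Since $(X-1)^q\equiv X^q-1\pmod p$, the operator $(E-I)^q$ lies in $p\,\Z[E]$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:mod}
Suppose that the upper layer is a $q$-layer. Let $k\ge1$ be an integer, let $P$ be a $k$-polynomial, and put $k'=8q\kappa k$. In time $2^{O(k')}$ one can find a $k'$-polynomial $P'$ and a decoder $H$ with $O(k')$-bit parameters such that $P(g(y))=H(P'(y))$ for all $y$.
\end{lemma}

\begin{proof}
Let $q$ be a power of the prime $p$, and let $M=p^K$ be the least power of $p$ exceeding $2^{k+1}$. Then $K\le k+2$ and $M\le p\,2^{k+1}$. Let $P'$ be the multilinear expansion of $P(g(y))$ with every coefficient reduced modulo $M$ into $[0,M)$. Since $|P(g(y))|\le2^k<M/2$, we have $P(g(y))=H_{M,1}(P'(y))$.

\emph{Degree.} Consider a monomial $g_1\cdots g_h$ of $P$, where $h\le k$. Expand each $g_i$ by Lemma~\ref{lem:periodic} and multiply out. Each resulting term is a multiple of $y_{U_1\cup\dots\cup U_h}$ for some sets $U_1,\dots,U_h$. Its coefficient is divisible by $p$ to the power
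\[ \sum_{i\le h}\Bigl\lfloor\frac{|U_i|}q\Bigr\rfloor\ge\frac{|U_1\cup\dots\cup U_h|}q-k. \]
So every term of degree at least $q(k+K)$ vanishes modulo $M$. Hence $\deg P'\le q(2k+2)\le4qk$.

\emph{Weight.} The polynomial $P$ has at most $2^k$ monomials, and each of them depends on at most $k2^\kappa$ of the variables $y$. By Claim~\ref{clm:count}, $P'$ has at most $2^ke^k2^{4q\kappa k}$ monomials. Each coefficient is less than $M$. The logarithm of the weight is therefore at most
\[ k+k\log e+4q\kappa k+(k+1+\log p)\le8q\kappa k, \]
where we used $q\ge2$ and $\log p\le q$.

\emph{Time.} For each monomial of $P$, list the sets of at most $4qk$ variables on which it depends. Compute the coefficient of each set by M\"obius inversion from at most $2^{4qk}$ evaluations. This takes time $2^{O(k')}$.
\end{proof}

\subsection{Boolean layers}

\begin{lemma}\label{lem:bool}
Suppose that the upper layer is a Boolean layer. Let $k\ge\kappa$ be an integer, let $P$ be a $k$-polynomial, and put $k'=40\kappa k$. In time $2^{O(k')}$ one can find a $k'$-polynomial $P'$ and a decoder $H$ with $O(k')$-bit parameters such that $P(g(y))=H(P'(y))$ for all $y$.
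\end{lemma}

\begin{proof}
An AND node is the indicator that all its inputs are $1$. An OR node is $1$ minus the indicator that all its inputs are $0$. Substituting these expressions in $P$ and multiplying out gives
\[ P(g(y))=\sum_ic_i\chi_i(y),\qquad\sum_i|c_i|\le2^{2k}. \]
Here the $c_i$ are nonzero integers, and each $\chi_i$ is a conjunction of at most $N:=k2^\kappa$ conditions of the form $y_j=0$ or $y_j=1$. Thus $\chi_i(y)=1$ exactly when $v_i(y)=0$, where $v_i(y)\in\F_2^N$ is a vector each of whose coordinates is $y_j$, $y_j+1$ or $0$.

\emph{From conjunctions to parities.} Let $B\subseteq\F_2^N$ be given by Fact~\ref{fact:bias} with $\varepsilon=2^{-2k-2}$. Since $\kappa\le k$, we have $N\le2^{2k}$, and so $|B|\le2^{8k+6}\le2^{14k}$. Define
\[ Q(y)=\sum_ic_i\sum_{u\in B}(-1)^{\langle u,v_i(y)\rangle}. \]
The inner sum equals $|B|$ if $\chi_i(y)=1$, and otherwise has absolute value at most $\varepsilon|B|$. Consequently, for every $y$,
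\[ \Bigl|\frac{Q(y)}{|B|}-P(g(y))\Bigr|\le\frac14\qquad\text{and}\qquad|Q(y)|\le2^{16k}. \]
Put $M=2^{16k+2}\le2^{18k}$, and let $P'$ be the multilinear expansion of $Q$ with every coefficient reduced modulo $M$ into $[0,M)$. Then $P(g(y))=H_{M,|B|}(P'(y))$.

\emph{Degree.} Each sign $(-1)^{\langle u,v_i(y)\rangle}$ equals $\pm\prod_{j\in U}(1-2y_j)$ for some set $U$ of variables of $\chi_i$. In this product, a monomial of degree $h$ has coefficient $\pm2^h$. Hence $\deg P'\le18k$.

\emph{Weight.} Every monomial of $P'$ lies within the variables of a single $\chi_i$, and there are at most $2^{2k}$ indices $i$. By Claim~\ref{clm:count}, the logarithm of the weight is at most
\[ 2k+k\log e+18\kappa k+18k\le40\kappa k. \]

\emph{Time.} For each $i$ and each $u\in B$, we write down the terms of degree at most $18k$ directly. This takes time $2^{O(k')}$.
\end{proof}

\section{Depth reduction}\label{sec:reduction}

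We first record the properties of the quantity defined in \eqref{eq:lambda}.

\begin{claim}\label{clm:lambda}
Let $\lambda=\lambda(m,d,S)$. Then
\begin{enumerate}
\item $\lambda\ge\max\{4,m,d,\log S\}$;
\item $\lambda(m,ad,S^a)=\lambda^a$ for every positive integer $a$;
\item $\log\lambda\le3d\log m+3\sqrt{2d^2+d\log S}$.
\end{enumerate}
In particular, if $S=n^{O(1)}$ and $d\log m=o(\log n)$, then $\lambda=n^{o(1)}$.
\end{claim}

\begin{proof}
Put $\xi=\lceil(\log S)/d\rceil+1\ge2$, so that $\lambda=(m\xi^r)^d$. The first item follows from $\lambda\ge m\xi^d$ and $\xi^d\ge1+d(\xi-1)$. The second is immediate. For the third, we use the inequality
\begin{equation}\label{eq:power}
y^r\le r!\,e^y\le m\,e^y\qquad(y\ge0).
\end{equation}
With $y=\sqrt\xi$ it gives $\xi^r\le m^2e^{2\sqrt\xi}$. Hence $\log\lambda\le3d\log m+3d\sqrt\xi$, and it remains to note that $\xi\le2+(\log S)/d$.
\end{proof}

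\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Take the layered circuit of Lemma~\ref{lem:layered}. The sum of its $T$ output nodes is a $k_0$-polynomial, where
\[ k_0=\kappa+\lceil\log T\rceil\le2\kappa\log(2T). \]
Remove the layers one at a time, from the top, using Lemmas~\ref{lem:mod} and~\ref{lem:bool}. The parameter only increases, so the hypothesis $k\ge\kappa$ of Lemma~\ref{lem:bool} always holds. One block multiplies the parameter by
\[ (40\kappa)^2\prod_{i\le r}(8q_i\kappa)\le m(40\kappa)^{r+2}. \]
After $2d$ blocks we hold a polynomial in literals and constants. Substituting $1-x_j$ for each negative literal at most doubles the parameter. We obtain a $k_1$-polynomial $P$ in $x$, with
\[ k_1\le4\kappa\,\bigl(m(40\kappa)^{r+2}\bigr)^{2d}\log(2T). \]
Let $H$ be the composition of the decoders, with the last one applied first. Then $H(P(x))=\sum_iF_i(x)$ for all $x$.

It remains to bound $k_1$. With $\xi$ as in Claim~\ref{clm:lambda}, we have $\kappa\le\xi+\log m\le\xi(1+\log m)$. By \eqref{eq:power}, $(1+\log m)^r\le m\,e^{1+\log m}\le m^4$. Also $40^r\le2^{6r}\le m^6$. Therefore
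\[ (40\kappa)^r\le(m\xi^r)^{10},\qquad m(40\kappa)^{r+2}\le m(40\kappa)^{3r}\le(m\xi^r)^{31},\qquad4\kappa\le\lambda^{10}. \]
It follows that $k_1\le\lambda^{72}\log(2T)=k$.

By Claim~\ref{clm:lambda}, the layered circuit has size $2^{O(k)}$ and $O(k)$ layers. So the construction takes time $2^{O(k)}\poly(n)$. The function $H$ is a composition of $O(k)$ decoders with $O(k)$-bit parameters, and can be evaluated in time $\poly(k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}, item 1]
Apply the theorem with $T=1$, so that $k=\lambda^{72}$. Reduce the coefficients of $P$ modulo $M=2^{k+2}$ into $[0,M)$, and take as many copies of each monomial as its new coefficient. This gives at most $2^{2k+2}$ AND gates of fan-in at most $k$. The number of them that are satisfied determines $P(x)$ modulo $M$. It therefore determines $P(x)$, and hence the output.
\end{proof}

\section{Satisfiability algorithms}\label{sec:sat}

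The algorithms in this section follow Williams \cite{Williams14,Williams18}, with Theorem~\ref{thm:reduction} in place of the Beigel--Tarui reduction.

\subsection{Counting satisfying assignments}

\begin{theorem}[Corollary~\ref{cor:main}, item 2]\label{thm:sat}
There is an absolute constant $C$ such that the satisfying assignments of an $(m,d,S)$-formula on $n$ variables can be counted deterministically in time $2^{n-n/\lambda^C}\poly(n,m,d,S)$, where $\lambda=\lambda(m,d,S)$.
\end{theorem}

\begin{proof}
Let $c_0\ge1$ be an integer such that the construction in Theorem~\ref{thm:reduction} takes time $2^{c_0k}\poly(n)$. Choose $C$ so that $2c_0\lambda^{72}\le\lambda^C$ for all $\lambda\ge4$, and put
\[ t=\Bigl\lfloor\frac n{2c_0\lambda^{72}}\Bigr\rfloor-1. \]
Then $t\ge n/\lambda^C-2$. If $t<1$, exhaustive search meets the stated bound.

Otherwise, fix the last $t$ variables in all possible ways, and apply Theorem~\ref{thm:reduction} to the resulting $T=2^t$ formulae. Here $k=\lambda^{72}(t+1)\le n/(2c_0)$, so $P$ and $H$ are found in time $2^{n/2}\poly(n)$.

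We evaluate $P$ at all $2^{n-t}$ points by Yates's algorithm. Store its coefficients in an array indexed by sets of variables. For each variable $j$ in turn, add the entry at $U\setminus\{j\}$ to the entry at $U$, for every $U\ni j$. The array then holds the values of $P$. Apply $H$ to each entry and add up the results. The total time is $2^{n-t}\poly(n)$, since $t\le n/2$.
\end{proof}

\subsection{Threshold functions at the leaves}\label{sec:thr}

A \emph{threshold function} is the indicator of an inequality $\sum_jw_jx_j>\theta$. On $n$ variables, the weights and $\theta$ can always be taken to be integers of $O(n\log n)$ bits \cite{MTT}. Threshold functions are closed under negations and projections.

\begin{theorem}\label{thm:satthr}
Theorem~\ref{thm:sat} holds, with a larger constant $C$, for $(m,d,S)$-formulae with $S\ge n$ whose leaves are threshold functions given by integers of at most $n^2$ bits.
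\end{theorem}

\begin{proof}
Fix the last $t$ variables in all ways, for a $t$ chosen below. Split the remaining variables into halves $x'$ and $x''$. Each leaf of each restricted formula tests whether $\alpha(x')>\beta(x'')$, for affine functions $\alpha,\beta$ that take nonnegative integer values of $O(n^2)$ bits. In terms of these bits, the test is the depth-$3$ formula
\[ \bigvee_i\Bigl(\alpha_i\wedge\neg\beta_i\wedge\bigwedge_{j>i}(\alpha_j\vee\neg\beta_j)\Bigr). \]
Substitute these formulae and regard the bits as new variables. Since $S\ge n$, we obtain $2^t$ ordinary $(m,ad,S^a)$-formulae, for an absolute constant $a$. By Claim~\ref{clm:lambda}, Theorem~\ref{thm:reduction} applies to them with $k=\lambda^{72a}(t+1)$. The number of new variables is $2^{O(k)}$.

Each of the at most $2^k$ terms of $P$ is a function of $x'$ times a function of $x''$. So the table of values of $P$ is the product of an $N\times2^k$ matrix and a $2^k\times N$ matrix, where $N=2^{\lceil(n-t)/2\rceil}$. Both matrices can be written down in time $2^{n/2+O(k)}$.

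Take $t=\lfloor n/(c_1\lambda^{72a})\rfloor-1$ for a large constant $c_1$, and use exhaustive search if $t<1$. Then $k\le n/c_1$. Hence $2^k\le N^{0.1}$, and the preparation takes time $O(2^{n-t})$. By Fact~\ref{fact:mm}, the product takes time $2^{n-t}\poly(n)$. We finish by applying $H$ to each entry and summing.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Fix the language $L$ of Fact~\ref{fact:hierarchy}, and the proof system for it given by Fact~\ref{fact:pcp}. The arguments of Sections~\ref{sec:proofs} and~\ref{sec:hard} also apply to formulae with threshold leaves. One only has to use Theorem~\ref{thm:satthr} in place of Theorem~\ref{thm:sat}, and to guess weights of $O(n\log n)$ bits in Lemma~\ref{lem:main}.

\subsection{Valid proofs do not have small formulae}\label{sec:proofs}

\begin{lemma}\label{lem:main}
There is a constant $\gamma>0$ such that, for infinitely many $x\in L$, no valid proof for $x$ is computed by an $(m,d,S)$-formula with $S\ge|x|$ and $\lambda(m,d,S)\le|x|^\gamma$.
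\end{lemma}

\begin{proof}
Let $a\ge3$ be an integer such that, for all large $n$, the $3$-CNF $\psi$ has at most $n^{a-1}$ occurrences of literals. Let $C\ge2$ be an integer for which Theorem~\ref{thm:sat} holds, and put $\gamma=1/(2aC)$. Suppose that the lemma fails for this $\gamma$. Consider the following nondeterministic algorithm on an input $x$ of large length $n$.
\begin{enumerate}
\item Guess $m,d,S$ with $S\ge n$ and $\lambda:=\lambda(m,d,S)\le n^\gamma$. Guess an $(m,d,S)$-formula $W$ on $\ell$ variables.
\item Form $\Phi(z)=\psi\bigl(W(\rho_1(z)),\dots,W(\rho_\tau(z))\bigr)$.
\item Count the satisfying assignments of $\Phi$, and accept if there are $2^\ell$ of them.
\end{enumerate}
A branch accepts exactly when $W$ computes a valid proof for $x$. By our supposition, the algorithm therefore accepts $L$, once finitely many inputs are handled by a table.

The maps $\rho_j$ are projections, so each $W(\rho_j(z))$ and its negation are $(m,d,S)$-formulae. Thus $\Phi$ has depth at most $d+2\le ad$ and size at most $n^{a-1}S\le S^a$. By Claim~\ref{clm:lambda}, we have $\lambda(m,ad,S^a)=\lambda^a$, and $m,d,S\le2^\lambda$. The first two steps take time $2^{O(\lambda)}\poly(n)$. By Theorem~\ref{thm:sat}, the third takes time
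\[ 2^{\ell-\ell/\lambda^{aC}}\cdot2^{O(\lambda)}\poly(n)\le2^{n-\sqrt n+O(n^{1/4})}, \]
because $\lambda^{aC}\le\sqrt n$ and $n\le\ell\le n+O(\log n)$. This contradicts Fact~\ref{fact:hierarchy}.
\end{proof}

\subsection{The hard languages}\label{sec:hard}

The \emph{circuit value problem} is the language in $\mathsf P$ of pairs $(\Gamma,i)$ such that the circuit $\Gamma$ accepts the string $i$. We use an encoding in which $\Gamma$ can be padded and $i$ is written in plain.

\begin{theorem}\label{thm:cvp}
If $\NEXP\subseteq\Ppoly$, then the circuit value problem on inputs of length $N$ has no $(m,d,S)$-formulae with $S\ge N$ and $\lambda(m,d,S)=N^{o(1)}$.
\end{theorem}

\begin{proof}
Checking that a truth table is a valid proof for $x$ is an exponential-time verifier for $L$. By Fact~\ref{fact:witness}, every $x\in L$ of length $n$ has a valid proof computed by a circuit $\Gamma$ of size $\poly(n)$. Pad $\Gamma$ so that the pairs $(\Gamma,i)$ with $i\in\zo^\ell$ have a length $N$ with $n\le N\le\poly(n)$.

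Suppose that formulae as in the statement exist. In the formula for length $N$, fix all input bits other than those of $i$. The result is an $(m,d,S)$-formula computing a valid proof for $x$, with $S\ge n$ and $\lambda(m,d,S)=n^{o(1)}$. This holds for all $x\in L$, contradicting Lemma~\ref{lem:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nexp}]
Suppose that every language in $\NEXP$ has polynomial-size formulae with $d\log m=o(\log n)$. These formulae can be evaluated by polynomial-size circuits, so $\NEXP\subseteq\Ppoly$. The circuit value problem is itself in $\NEXP$, so it has such formulae. We may take their size bound to be at least the input length $N$. Claim~\ref{clm:lambda} then gives $\lambda=N^{o(1)}$, contradicting Theorem~\ref{thm:cvp}.
\end{proof}

Theorem~\ref{thm:cvp} also recovers the lower bound of \cite{CP} for polynomial-size circuits. For fixed $m$, such a circuit of depth $d=o(\log n/\log\log n)$ unfolds to a formula of size $n^{O(d)}$, for which $\lambda=(\log n)^{O(d)}=n^{o(1)}$.

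\begin{proof}[Proof of Corollary~\ref{cor:main}, item 3]
Let $L^*$ consist of the strings $1^n0\,x\,i$, with $x\in L\cap\zo^n$ and $i\in\zo^{\ell(n)}$, such that the lexicographically first valid proof $\pi$ for $x$ has $\pi(i)=1$. This proof can be found bit by bit with $2^{O(n)}$ queries of length $2^{O(n)}$ to an $\mathsf{NP}$ oracle. So $L^*\in\ENP$.

Put $c=\gamma/4$, and fix $m$ and a function $d=d(N)=o(\log N)$. Suppose that $L^*$ has $(m,d,S)$-formulae at all large lengths $N$, where $S=\lfloor2^{d\cdot N^{c/(rd)}}\rfloor$. Since $e^y\ge y^2/2$ for $y\ge 0$, we have
\[ d\cdot N^{c/(rd)}\ge\frac{(c\ln N)^2}{2r^2d}=\omega(\log N), \]
so $S\ge N$ for large $N$. Moreover,
\[ \lambda(m,d,S)\le m^d\bigl(3N^{c/(rd)}\bigr)^{rd}=(3^rm)^dN^c\le N^{\gamma/2} \]
for large $N$. Given $x\in L$ of large length $n$, take $N=2n+1+\ell(n)\le n^2$ and fix the prefix $1^n0\,x$. We obtain a formula for a valid proof for $x$, with $S\ge n$ and $\lambda\le n^\gamma$. This contradicts Lemma~\ref{lem:main}.
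\end{proof}

\subsection{The boundary with $\NC^1$}

We end with the standard simulations showing that Theorem~\ref{thm:nexp} reaches the boundary of nonuniform $\NC^1$.

\begin{proposition}\label{prop:nc1}
Every language with polynomial-size formulae satisfying $d\log m=O(\log n)$ is in $\NC^1$. Conversely, for every $\varepsilon>0$, every language in $\NC^1$ has polynomial-size formulae with AND and OR gates of depth at most $\varepsilon\log n$, for all large $n$.
\end{proposition}

\begin{proof}
For the first statement, apply Lemma~\ref{lem:balance} with $f=m$, and write residues in binary. Adding $m$ numbers of $O(\log m)$ bits takes depth $O(\log m)$ with gates of fan-in two. So does computing any function of $O(\log m)$ bits. Hence each level of the tree can be simulated in depth $O(\log m)$, and the total depth is $O(d\log m+\log S)=O(\log n)$.

For the converse, take a formula of fan-in two and depth $b\log n$, and cut it into slices of height $h=\lceil3b/\varepsilon\rceil$. Each piece, and its negation, is a function of at most $2^h$ inputs. It therefore has a DNF with at most $2^{2^h+h}$ occurrences of literals. Substituting these DNFs into one another gives a formula of depth $2\lceil(b\log n)/h\rceil$ and size $2^{(2^h+h)\lceil(b\log n)/h\rceil}=n^{O(1)}$. The depth is at most $\varepsilon\log n$ for large $n$.
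\end{proof}

\end{document}
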